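# A flat modular compactification of the universal moduli space of principal bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every connected reductive complex group $G$ and every $g\ge2$ we construct a moduli space, flat and projective over $\overline{\mathcal M}_g$, whose fibre over a smooth curve is Ramanathan's moduli space of semistable $G$-bundles. The basic limit objects are self-dual torsion-free sheaves of Lie algebras, glued at each node from two opposite parahoric subalgebras. For simple $G$ the moduli stack is smooth with normal crossing boundary. For simple, simply connected $G$, its generalized theta functions of each level form a vector bundle on $\overline{\mathcal M}_g$ and have no higher cohomology. We also prove that the algebra of conformal blocks on $\overline{\mathcal M}_g$ is finitely generated for every simple Lie algebra.

## 1. Introduction

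Gieseker [Gi], Nagaraj–Seshadri [NS] and Kausz [K1] constructed a normal crossing degeneration of the moduli of vector bundles as the curve acquires a node. In [K2], Kausz decomposed the theta functions on the special fibre and showed that their number is the same as on the general fibre. The problem behind this work, which he calls the "quest for a good compactification" [K3], is to construct such degenerations for every reductive group and every stable curve. Wilson [Wi, §1] states the requirements. The space should be flat and projective over $\overline{\mathcal M}_g$, corepresent a moduli functor, and contain the moduli of semistable $G$-bundles as a dense open subset.

The best previous results known to me are these.

* For $\mathrm{GL}_n$ there are compactifications over $\overline{\mathcal M}_g$ by Caporaso [Ca] and Pandharipande [Pa]. Faltings [F2] treated orthogonal and symplectic torsion-free sheaves.
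* For $\mathrm{SL}_n$, Halpern-Leistner, Fernandez Herrero, Inchiostro and Stephens [HHIS] have announced a proper flat good moduli space over $\overline{M}_g$.
* For semisimple $G$ there are projective moduli spaces of singular principal bundles [MC, MS]. They are not known to meet the requirements above [Wi].
* For a one-parameter family acquiring a single node, Solis [So] constructed a complete stack. Balaji [Ba] constructed a proper flat degeneration when $G$ is simple and simply connected and the special fibre is irreducible with one node.
* The algebra of conformal blocks is finitely generated in type $A$ [BG, MY], in type $C$ [Wi], and in all classical types [ZZ]. Its Proj is a flat compactification, but no moduli interpretation in families is known in general. Belkale–Gibney and Moon–Yoo asked whether finite generation holds in all types.

We solve the compactification problem for all groups. We work over $\mathbb C$ with $g\ge2$.

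**Theorem A.** *Let $G$ be connected and reductive. The moduli problem of Definitions 2.2 and 5.2 is an algebraic stack $\mathcal X_G$, flat over $\overline{\mathcal M}_g$. It has an open substack $\mathcal X_G^{ss}$ with the following properties.*

1. *Over $\mathcal M_g$, the stacks $\mathcal X_G$ and $\mathcal X_G^{ss}$ are those of all $G$-bundles and of semistable $G$-bundles.*
2. *For each topological type, $\mathcal X_G^{ss}$ has a relative good moduli space $X_G$, which is flat and projective over $\overline{\mathcal M}_g$. Its fibre over a smooth curve is Ramanathan's moduli space.*
3. *If $G$ is simple, of any isogeny type, then $\mathcal X_G$ is smooth and its boundary is a normal crossing divisor. If $G$ is also adjoint, the smoothing parameter of each node is $q=\prod_{i\in I}t_i^{n_i}$ in local coordinates on $\mathcal X_G$. Here $I$ is a nonempty set of vertices of the affine Dynkin diagram, and the $n_i$ are their marks.*

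**Theorem B.** *Let $G$ be simple and simply connected.*

1. *For each $\ell\ge0$, the level $\ell$ theta bundle has a natural extension $\Theta_\ell$ to $\mathcal X_G$. On the fibre over any stable curve $C$ we have $H^i(\mathcal X^{ss}_{G,C},\Theta_\ell)=0$ for $i>0$. The spaces $H^0(\mathcal X^{ss}_{G,C},\Theta_\ell)$ are the fibres of a vector bundle on $\overline{\mathcal M}_g$ whose rank is the Verlinde number.*
2. *The sheaf of algebras of conformal blocks $\bigoplus_{\ell\ge0}\mathbb V^*_{\mathfrak g,\ell}$ on $\overline{\mathcal M}_g$ is finitely generated.*

Part 1 is the analogue of [K2, Theorem 8.1] for these groups and all stable curves. Its proof of constancy does not use the Verlinde formula. Part 2 is new for $G_2,F_4,E_6,E_7,E_8$. We do not treat marked points or the direct sum decomposition of [K2].

**Sources of the ideas.** The local model is an affine version of De Concini and Procesi's realization of the wonderful compactification by subalgebras of $\mathfrak g\oplus\mathfrak g$. Its combinatorics is that of Solis's embedding of the loop group [So]. The main new point is that this model is versal, provided all invariant forms are required to be regular at the node. The use of tensors in invariant theory follows Gieseker, Gómez–Sols and Schmitt, and our semistability condition is modelled on [MS]. The use of [BCHM] for conformal blocks goes back to [MY].

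**Conventions.** For a stable curve $C\to S$, let $C^\circ$ be the locus where it is smooth. A *torsion-free* sheaf on $C$ is finitely presented, $S$-flat, and torsion-free on fibres. Duals of such sheaves commute with base change, since the fibres are Gorenstein curves. The letter $k$ denotes an algebraically closed extension of $\mathbb C$, and a *trait* is $\operatorname{Spec}k[[\pi]]$. We write $\mathrm{Bun}_G$ for the stack of $G$-bundles on stable curves, and $\mathrm{Bun}_G^\circ$ for its part over $\mathcal M_g$.

Good moduli spaces commute with base change and preserve flatness [Al]. We also use [AHH, Theorem A.8]:

**(V)** Given a map from the spectrum of a discrete valuation ring to a good moduli space, any lift of its generic point to the stack extends after a finite extension.

## 2. The local model

In §§2–4, $G$ is simple and adjoint. Its Lie algebra $\mathfrak g$ has dimension $N$, rank $r$, Cartan subalgebra $\mathfrak t$ and Killing form $\kappa$.

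By Weyl's polarization theorem there is a finite set $\mathcal T$ of invariant multilinear forms on $\mathfrak g$ such that, for every $n$, the functions $\tau(u_{j_1},u_{j_2},\dots)$ with $\tau\in\mathcal T$ generate $\mathbb C[\mathfrak g^n]^G$. We include in $\mathcal T$ the forms $\kappa$ and $\kappa([u,v],w)$, and a volume form.

The quotient $G\backslash\mathrm{Isom}(\mathbb C^N,\mathfrak g)$ is the open subset of $\mathfrak g^N/\!/G$ where $\kappa$ is nondegenerate. Hence:

**(T)** A $G$-bundle is the same as a vector bundle of rank $N$ with forms $(\tau)_{\tau\in\mathcal T}$ that satisfy a fixed set of multilinear identities, with $\kappa$ nondegenerate.

Let $\hat{\mathfrak g}=\mathfrak g[z^{\pm1}]=\bigoplus_\beta\hat{\mathfrak g}_\beta$ be the affine root decomposition, with $\hat{\mathfrak g}_0=\mathfrak t$. Let $\alpha_0,\dots,\alpha_r$ be the simple affine roots, and let $\delta=\sum n_i\alpha_i$ be the weight of $z$, so $n_0=1$. Choose $e_i\in\hat{\mathfrak g}_{\alpha_i}$ and $f_i\in\hat{\mathfrak g}_{-\alpha_i}$ with $\kappa(e_i,f_i)=1$.

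Put $B=\mathbb C[t_0,\dots,t_r]$, and write $t^\beta=\prod t_i^{b_i}$ for $\beta=\sum b_i\alpha_i$. Consider the node
$$O=B[x,y]/(xy-t^\delta)\subset B[z^{\pm1}]^{2},\qquad x=(z,\,t^\delta z),\quad y=(t^\delta z^{-1},\,z^{-1}).$$
The two factors are $O[1/x]$ and $O[1/y]$. Define $\mathfrak L\subset(B\otimes\hat{\mathfrak g})^{2}$ to be the $B$-span of the elements
$$(u,\,t^\beta u)\quad(u\in\hat{\mathfrak g}_\beta),\qquad (t^\beta u,\,u)\quad(u\in\hat{\mathfrak g}_{-\beta}),\qquad\beta\ge0.\tag{1}$$

**Lemma 2.1.** *$\mathfrak L$ is a torsion-free sheaf of Lie algebras on $\operatorname{Spec}O\to\operatorname{Spec}B$. Every $\tau\in\mathcal T$ takes values in $O$ on $\mathfrak L$, and $\kappa$ identifies $\mathfrak L$ with its dual. As a Lie algebra over $O$, it is generated by the diagonal $\mathfrak t$ and the elements $\mathbf e_i=(e_i,t_ie_i)$, $\mathbf f_i=(t_if_i,f_i)$.*

*Proof.* After inverting the $t_i$, multiplication by $t^\beta$ in weight $\beta$ defines automorphisms of $B\otimes\hat{\mathfrak g}$ and of $B[z^{\pm1}]$. They respect the bracket, the module structure and every $\tau$. The sets $\mathfrak L$ and $O$ consist of the points of their graphs with coefficients in $B$. So $\mathfrak L$ is a Lie algebra over $O$ on which the forms are $O$-valued.

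Multiplication by $x$ or $y$ replaces $\beta$ by $\beta+\delta$ in the corresponding half of (1). Hence $\mathfrak L$ is a finite $O$-module, and $\mathfrak L[1/x]$ and $\mathfrak L[1/y]$ are the two factors $B\otimes\hat{\mathfrak g}$. It is a direct summand of their product as a $B$-module, so it is flat with torsion-free fibres.

If $\kappa(w,\mathfrak L)\subset O$, then the two components of the pairing of $w$ with each element (1) have the same constant term. Weight by weight, this says $w\in\mathfrak L$. Finally, the $e_i$ and the $f_i$ generate the positive and negative parts of $\hat{\mathfrak g}$. ∎

For $\emptyset\ne I\subset\{0,\dots,r\}$, set $t_i=0$ for $i\in I$ and $t_i=1$ otherwise, and complete at the node. The result is
$$\mathfrak L_I=\mathfrak p_I^+\times_{\mathfrak l_I}\mathfrak p_I^-\ \subset\ \mathfrak g((x))\oplus\mathfrak g((y)).$$
Here $\mathfrak p_I^\pm$ are opposite parahoric subalgebras, and their common Levi quotient $\mathfrak l_I$ has simple roots $\alpha_i$, $i\notin I$. The case $I=\{0\}$ is an ordinary bundle.

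**Definition 2.2.** A *$G$-sheaf* on $C\to S$ is a torsion-free sheaf $\mathcal F$, together with a $G$-bundle $E$ on $C^\circ$ and an isomorphism $\mathcal F|_{C^\circ}\cong\operatorname{ad}E$, such that

* every $\tau\in\mathcal T$ extends to an $\mathcal O_C$-valued form on $\mathcal F$, and
* $\kappa:\mathcal F\to\mathcal F^\vee$ is an isomorphism.

It is *balanced* if, at every node of every geometric fibre, its completed stalk is some $\mathfrak L_I$, for suitable coordinates and trivializations of $E$ on the two punctured branches. Let $\mathcal X_G$ be the stack of stable curves with a balanced $G$-sheaf.

The extensions of the forms are unique, because $C^\circ$ is schematically dense. The form $\kappa([u,v],w)$ and self-duality make $\mathcal F$ a sheaf of Lie algebras.

**Lemma 2.3.** *Let $C$ be a stable curve over a trait, with smooth generic fibre. Let $E$ be a $G$-bundle on the complement $j:U\hookrightarrow C$ of finitely many closed points. Then $j_*\operatorname{ad}E$ is a balanced $G$-sheaf. Every $G$-sheaf on $C$ is of this form.*

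*Proof.* On the normal surface $C$, a coherent sheaf is torsion-free in our relative sense exactly when it is reflexive. Forms and self-duality extend across points. At regular points reflexive sheaves are free, so $E$ extends there by (T). It remains to prove that the sheaf is balanced.

The completed local ring at a node is $k[[\xi,\eta]]^{\mu_n}$, with $x=\xi^n$, $y=\eta^n$, $\pi=\xi\eta$. The pullback of $E$ extends to an equivariant bundle over $k[[\xi,\eta]]$. This bundle is determined by the action $\mu_n\to G$ on its closed fibre, since $G$ is smooth and $\mu_n$ is linearly reductive.

Up to conjugacy, the action is the restriction of a cocharacter $\lambda$ with $\lambda/n$ in the fundamental alcove. Its Kac coordinates are $s_0=n-\theta(\lambda)$, where $\theta$ is the highest root, and $s_i=\alpha_i(\lambda)$ for $i\ge1$. They are nonnegative, and $\sum n_is_i=n$.

For $\beta=\alpha+a\delta$ put $s(\beta)=\alpha(\lambda)+an$. The completed stalk $(\mathfrak g\otimes k[[\xi,\eta]])^{\mu_n}$ is topologically spanned over $k[[\pi]]$ by $\xi^{s(\beta)}\mathfrak g_\alpha$ and $\eta^{s(\beta)}\mathfrak g_{-\alpha}$ for $\beta\ge0$. Trivialize $E$ by $\lambda(\xi)$ where $x\ne0$, and by $\lambda(\eta)^{-1}$ where $y\ne0$. For $u\in\mathfrak g_\alpha$, the element $\xi^{s(\beta)}u$ becomes $(x^au,\ \pi^{s(\beta)}y^{-a}u)$. The other half is symmetric. These are the elements (1) with $t_i=\pi^{s_i}$. So the special fibre is $\mathfrak L_I$ with $I=\{i:s_i>0\}$. ∎

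**Lemma 2.4.** *Let $\Lambda=k[\epsilon]/(\epsilon^2)$, $q\in k\epsilon$, and $R=\Lambda[[x,y]]/(xy-q)$. Let $\mathcal F$ be a $G$-sheaf over $R$ deforming $\mathfrak L_I$. Then there are $t_i\in k\epsilon$ for $i\in I$, and $t_i=1$ for $i\notin I$, with $t^\delta=q$, such that $\mathcal F=\mathfrak L\otimes_OR$ in suitable lifts of the given trivializations.*

*Proof.* Let $Q=R[1/x]\times R[1/y]$. Lifting the trivializations embeds $\mathcal F$ in $\mathfrak g\otimes Q$.

*Step 1: root spaces.* Suppose $u\in\mathcal F\cap(\mathfrak t\otimes Q)$ reduces to a constant regular element of $\mathfrak t$. The invariant polynomials of $u$ lie in $R$, by the definition of a $G$-sheaf. The map $\mathfrak t\to\mathfrak g/\!/G$ is étale at regular elements. Therefore $u\in\mathfrak t\otimes R$.

Choose an element of $\mathfrak t$ on which the roots take distinct nonzero values, and lift it to $h\in\mathcal F$. A change of trivializations congruent to $1$ removes the root components of $h$. Then $h\in\mathfrak t\otimes R$. The eigenvalues of $\operatorname{ad}h$ lie in $R$ and differ by units, so
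$$\mathcal F=\mathcal F_0\oplus\bigoplus_\alpha\mathcal F_\alpha,\qquad\mathcal F_\alpha=\mathcal F\cap(\mathfrak g_\alpha\otimes Q).$$
The module $\mathcal F_0$ is generated by lifts of regular elements of $\mathfrak t$. Hence $\mathcal F_0=\mathfrak t\otimes R$.

*Step 2: the parameters.* Lift $\mathbf e_i,\mathbf f_i$ to root vectors $\tilde e_i,\tilde f_i\in\mathcal F$. We arrange that $t_i:=\kappa(\tilde e_i,\tilde f_i)$ lies in $\Lambda$. For $i\notin I$, rescale $\tilde f_i$ so that $t_i=1$.

For $i\in I$, write $\kappa(\tilde e_i,\tilde f_i)=\epsilon(c+ax+by)$ with $c\in k$. The element (1) attached to $zf_i$ has positive weight $\delta-\alpha_i$. It lies in the same $\mathfrak t$-root space as $\mathbf f_i$, and its pairing with $\mathbf e_i$ is $x$. Subtracting $\epsilon a$ times this element from $\tilde f_i$ removes the term $\epsilon ax$. The symmetric change in $\tilde e_i$ removes $\epsilon by$.

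*Step 3: the coordinates.* Let $\bar e_i,\bar f_i\in\mathfrak g$ be the values of $e_i,f_i$ at $z=1$. Change the trivializations by torus elements congruent to $1$, so that for $i\ge1$ the first component of $\tilde e_i$ is $\bar e_i$ and the second component of $\tilde f_i$ is $\bar f_i$. By Step 2 we then have $\tilde e_i=\mathbf e_i$ and $\tilde f_i=\mathbf f_i$ for $i\ge1$, and
$$\tilde e_0=(a_0,\ t_0b_0^{-1})\,\bar e_0,\qquad \tilde f_0=(t_0a_0^{-1},\ b_0)\,\bar f_0,$$
where $a_0\in R[1/x]$ lifts $x$ and $b_0\in R[1/y]$ lifts $y$.

Some Lie monomial of weight $\delta$ in the $e_i$ is nonzero. The same monomial in the $\tilde e_i$ lies in $\mathcal F_0=\mathfrak t\otimes R$. This shows that $\tilde x=(a_0,t^\delta b_0^{-1})$ lies in $R$. Likewise $\tilde y=(t^\delta a_0^{-1},b_0)\in R$, and $\tilde x\tilde y=t^\delta$.

Write $\tilde x=x+\epsilon\varphi$ and $\tilde y=y+\epsilon\psi$. Then $y\varphi+x\psi$ is a constant in $R/\epsilon$, hence zero. It follows that $t^\delta=q$, and that $\tilde x=ux$, $\tilde y=vy$ with $u,v\in1+\epsilon R$.

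Pick $j\in I$ and rescale $\tilde e_j$ by $u^{-1/n_j}$ and $\tilde f_j$ by $v^{-1/n_j}$. This does not change $t_j\in k\epsilon$. After repeating the normalization above, we have $\tilde x=x$ and $\tilde y=y$. Thus $\tilde e_i=\mathbf e_i$ and $\tilde f_i=\mathbf f_i$ for all $i$.

By Lemma 2.1, $\mathcal F$ contains $\mathfrak L\otimes_OR$. Nakayama's lemma gives equality. ∎

## 3. The stack

**Proposition 3.1.** *$\mathcal X_G$ is a smooth algebraic stack. At a point with stalks $\mathfrak L_{I_p}$ at the nodes $p$, it has a versal ring $k[[t_{p,i},w,v]]$, where $i\in I_p$. The map from the deformation ring $k[[q_p,w]]$ of the curve is*
$$q_p=\prod_{i\in I_p}t_{p,i}^{\,n_i}.\tag{2}$$
*In particular $\mathcal X_G$ is flat over $\overline{\mathcal M}_g$, and $\mathrm{Bun}_G^\circ$ is the complement of a normal crossing divisor.*

*Proof.* Let $\mathcal Q$ be the stack of all $G$-sheaves. Torsion-free sheaves form an algebraic stack. The functors $\mathrm{Hom}(\mathcal F^{\otimes n},\mathcal O_C)$ are affine and of finite type over it. The identities in (T) are closed conditions, and perfectness of $\kappa$ is open. So $\mathcal Q$ is algebraic, and representable of finite type over the stack of torsion-free sheaves.

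Let $(C,\mathcal F)$ be balanced. The case of smooth $C$ is classical, so assume $C$ is singular. Then $C^\circ$ is affine. Fix coordinates $x_py_p=q_p$ on the universal deformation of $C$. Let $A=k[[t_{p,i},w]]$, with $q_p$ given by (2).

A *datum* over an Artin local ring $\Lambda$ consists of a local map $A\to\Lambda$, a deformation of $E$ to $C^\circ_\Lambda$, and lifts of its trivializations on the punctured branches. By formal gluing with the model $\mathfrak L$ at each node, a datum gives a deformation of $(C,\mathcal F)$. Data lift along surjections of Artin rings, since $A$ and $G$ are formally smooth and $C^\circ$ is affine. By Lemma 2.4, every first order deformation comes from a datum.

Choose finitely many first order data that span the tangent spaces of both $\mathcal Q$ and $A$. Lift them to a formal datum over a power series ring $A'$. A map from a formally smooth base that is surjective on tangent spaces is formally smooth and has smooth target. So $A'$ is a power series ring over $A$, it is versal for $\mathcal Q$, and $\mathcal Q$ is smooth at $(C,\mathcal F)$.

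By (2), every balanced point lies in the closure of $\mathrm{Bun}_G^\circ$. By Lemma 2.3, every point of this closure is balanced. Thus the balanced locus is a union of irreducible components along which $\mathcal Q$ is smooth. It is therefore open and closed in $\mathcal Q$. ∎

## 4. The projective moduli space

A *$G$-filtration* of a $G$-sheaf $\mathcal F$ over $k$ is a finite decreasing filtration by saturated subsheaves $\mathcal F_{\ge w}$, $w\in\mathbb Z$, which at each geometric generic point is the weight filtration of a cocharacter of $G$. The cocharacter may depend on the component. We call $\mathcal F$ *semistable* if
$$\sum_w w\,\chi(\operatorname{gr}_w\mathcal F)\le0\quad\text{for every $G$-filtration.}$$
On a smooth curve this is Ramanathan's condition, which is equivalent to semistability of $\operatorname{ad}E$ [Ra]. Let $L=\det R\Gamma(\mathcal F)^{-1}$, a line bundle on $\mathcal X_G$.

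**Theorem 4.1.** *The semistable locus $\mathcal X_G^{ss}$ is open. It has a relative good moduli space that is flat and projective over $\overline{\mathcal M}_g$. A power of $L$ descends to a relatively ample line bundle on it.*

The statement is étale local on the base. So we work over a connected affine étale chart $S$. We may assume that $\mathcal O(1)=\mathcal O(\sigma_1+\dots+\sigma_d)$ is relatively ample, where the $\sigma_j$ are disjoint sections of $C^\circ$ with trivial normal bundles. Since $\det\operatorname{ad}E$ is trivial, $L\cong\det R\Gamma(\mathcal F(m))^{-1}$ for all $m$.

For large $m$ put $P=N(md+1-g)$ and $V=\mathbb C^P$. By density of $\mathrm{Bun}_G^\circ$, every balanced sheaf has $\chi(\mathcal F(m))=P$. Let $W\to S$ be the vector bundle with fibres
$$\bigoplus_{\tau\in\mathcal T}\mathrm{Hom}\big(V^{\otimes|\tau|},H^0(C,\mathcal O(|\tau|m))\big),$$
where $|\tau|$ is the number of arguments of $\tau$. Any linear map $\phi:V\to H^0(\mathcal F(m))$ gives a point $\phi^*\tau$ of $W$.

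Let $W^{ss}$ be the complement of the $\mathrm{SL}(V)$-nullcone. Its good quotient by $\mathrm{GL}(V)$ is $\operatorname{Proj}\mathcal O(W)^{\mathrm{SL}(V)}$, which is projective over $S$. Call a decreasing $\mathbb Q$-filtration of $V$ *admissible* for a point of $W$ if each form vanishes on $V_{\ge w_1}\otimes V_{\ge w_2}\otimes\cdots$ whenever $\sum w_i>0$. The Hilbert–Mumford criterion says that the point lies in $W^{ss}$ exactly when
$$\sum_w w\dim\operatorname{gr}_wV\le0\quad\text{for every admissible filtration.}\tag{3}$$

**Lemma 4.2.** *There is $m_0$ such that the following holds for $m\ge m_0$. If $\mathcal F$ is balanced over a geometric point of $S$ and $\phi^*\tau\in W^{ss}$, then $H^1(\mathcal F(m))=0$, the sheaf $\mathcal F(m)$ is globally generated, and $\phi$ is bijective.*

*Proof.* Giving $\ker\phi$ weight $1$ and the quotient weight $0$ is admissible. So $\phi$ is injective by (3).

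Let $\nu:\tilde C=\coprod\tilde C_v\to C$ be the normalization and $\Sigma$ the preimage of the nodes. The trivializations on the punctured branches extend $E$ to $\tilde C$. Let $\mathcal A$ be the adjoint bundle of this extension. The roots $\alpha+a\delta$ of $\mathfrak l_I$ have $|a|\le1$, so
$$\nu_*\mathcal A(-2\Sigma)\subset\mathcal F\subset\nu_*\mathcal A(\Sigma).\tag{4}$$

Let $d_v$ be the degree of $\mathcal O(1)$ on $\tilde C_v$, and put $a_v=md_v+\deg\Sigma|_{\tilde C_v}+1$. Let $\mu_{v,1},\dots,\mu_{v,N}$ be the Harder–Narasimhan slopes of $\mathcal A|_{\tilde C_v}$, with multiplicity. Index the Harder–Narasimhan filtration on $\tilde C_v$ by the weights $w_{v,i}=\mu_{v,i}/a_v$. This filters $\mathcal A$, and hence $V\subset H^0(\mathcal A(\Sigma)(m))$.

The filtration is admissible. Indeed, in characteristic zero minimal slopes add under tensor product, and a bundle of positive minimal slope has no nonzero map to $\mathcal O$.

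A semistable bundle of rank $n$ and slope $\mu$ has $h^0\le n(\mu+1)_+$, where $c_+=\max(c,0)$. Hence $\dim\operatorname{gr}_wV\le\sum_{w_{v,i}=w}a_v(1+w)_+$. Now (3) gives
$$0\ \ge\ P-\sum_w(1-w)\dim\operatorname{gr}_wV\ \ge\ P-\sum_{v,i}a_v(1-w_{v,i}^2)_+ .$$
A stable curve has at most $3g-3$ nodes and $2g-2$ components. Therefore
$$\sum_{v,i}a_v\min(1,w_{v,i}^2)\ \le\ N\sum_va_v-P\ \le\ 9N(g-1).$$
For $m>9N(g-1)$ this forces $\mu_{v,i}^2\le9N(g-1)a_v$. So all slopes of $\mathcal A(m)$ tend to infinity with $m$, uniformly in $(C,\mathcal F,\phi)$.

For large $m$ and every $p\in C$ we get $H^1(\mathcal A(-2\Sigma-\nu^{-1}p)(m))=0$. By (4), the direct image of this sheaf has finite colength in $\mathfrak m_p\mathcal F(m)$. Hence $H^1(\mathfrak m_p\mathcal F(m))=0$. This gives global generation and $H^1(\mathcal F(m))=0$. Thus $h^0(\mathcal F(m))=P$ and $\phi$ is bijective. ∎

The next lemma is a case of the root stack valuative criterion of [BIS]. We include a proof by Bruhat–Tits theory.

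**Lemma 4.3.** *Let $R\supset\mathbb C$ be a discrete valuation ring with uniformizer $\pi$ and fraction field $K$. Let $E$ be a $G$-torsor over $K$, and let $u_1,\dots,u_P\in\operatorname{ad}E$ be vectors on which all forms in $\mathcal T$ take values in $R$. For sufficiently divisible $n$, the torsor extends over $R[\pi^{1/n}]$ so that all $u_j$ are integral.*

*Proof.* By (T), extensions are lattices on which the forms are integral and $\kappa$ is unimodular. So we may assume $R$ complete. Apply (V) to $[\mathfrak g^P/G]\to\mathfrak g^P/\!/G$. It gives a finite Galois extension $K'/K$ and a trivialization of $E_{K'}$ in which the $u_j$ are integral.

Consider the points of the building of $G_{K'}$ whose parahoric Lie algebra contains every $u_j$. This set is nonempty, is a union of facets, and is stable under the Galois action defined by $E$. It is closed and convex, since in each apartment it is defined by affine root inequalities. By the Bruhat–Tits fixed point theorem it contains a Galois-stable facet. Let $b$ be the barycentre of that facet.

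For sufficiently divisible $n$, the point $b$ becomes hyperspecial over $K'(\pi^{1/n})$. By Abhyankar's lemma this field is unramified over $K(\pi^{1/n})$. The Lie lattice of $b$ is Galois-stable, so it descends to the required lattice. ∎

Let $Y$ parametrize pairs $(\mathcal F,\phi)$ with $\mathcal F$ balanced, $\mathcal F(m)$ globally generated, $H^1(\mathcal F(m))=0$, and $\phi$ an isomorphism. It is of finite type over a Quot scheme. Let $Y^{ss}$ be the preimage of $W^{ss}$. Then $\mathcal U_m=[Y^{ss}/\mathrm{GL}(V)]$ is an open substack of $\mathcal X_{G,S}$.

**Lemma 4.4.** *For $m\ge m_0$, the map $Y^{ss}\to W^{ss}$ is a closed immersion.*

*Proof.* The form $\phi^*\kappa$ is the composite
$$V\otimes\mathcal O(-m)\twoheadrightarrow\mathcal F\cong\mathcal F^\vee\hookrightarrow V^*\otimes\mathcal O(m).$$
So $\phi^*\tau$ determines the quotient $\mathcal F$ and all its forms, over any base. The map is therefore a monomorphism.

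It remains to prove properness. It suffices to check the valuative criterion, up to finite extension, on traits whose generic point lies in the dense open set of smooth curves. So let $(E,\phi)$ be given on the smooth generic fibre, and suppose $\phi^*\tau$ extends to a map from the trait to $W^{ss}$.

At each generic point of the special fibre, $\pi$ is a uniformizer. By Lemma 4.3, after extracting a root of $\pi$, the bundle $E$ extends over these points so that $\phi(V)$ is integral. It is then defined outside finitely many closed points. Lemma 2.3 gives a balanced sheaf $\mathcal F$, and $\phi(V)\subset H^0(\mathcal F(m))$ by reflexivity. Lemma 4.2, applied to the special fibre, shows that $(\mathcal F,\phi)$ is a point of $Y^{ss}$. ∎

*Proof of Theorem 4.1.* By Lemma 4.4, $\mathcal U_m$ has a good moduli space projective over $S$. A power of $L=(\det V)^{-1}$ descends to an ample bundle on it. The space is flat over $S$ by Proposition 3.1. We must show that $\mathcal U_m$ is the semistable locus for all large $m$.

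*Step 1: $\mathcal U_m$ is dense.* Let $E$ be semistable on a smooth curve, with $md\ge2g$. Then $E$ gives a point of $Y$. A subsheaf of $\operatorname{ad}E(m)$ of rank $n$ has slopes at most $md$, so it has $h^0\le nP/N$.

Given an admissible filtration of $V$, let $N_w$ be the jumps in rank of the subsheaves it generates. The volume form belongs to $\mathcal T$, so $\sum wN_w\le0$. Summation by parts gives $\sum w\dim\operatorname{gr}_wV\le\frac PN\sum wN_w\le0$. Hence $E\in\mathcal U_m$. Semistable bundles are dense in $\mathrm{Bun}_G^\circ$, so $\mathcal U_m$ is dense.

*Step 2: invariants extend.* A homogeneous invariant $\psi\in\mathcal O(W)^{\mathrm{SL}(V)}$ of positive degree defines a section $s_\psi$ of some $L^n$ on $\mathcal U_m$, with $n>0$. Take a trait in $\mathcal X_{G,S}$ with generic point in $\mathcal U_m$. Choose a basis $\phi$ of the free $k[[\pi]]$-module $H^0(\mathcal F(m))$. By the definition of the determinant of cohomology,
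$$\operatorname{ord}s_\psi=\operatorname{ord}\psi(\phi^*\tau)+n\cdot\operatorname{length}H^1(\mathcal F(m))\ \ge\ 0 .$$
So $s_\psi$ extends to the smooth stack $\mathcal X_{G,S}$. If it is nonzero at the closed point, that point lies in $\mathcal U_m$ by Lemma 4.2. Thus $\mathcal U_m$ is the union of the nonvanishing loci of the $s_\psi$.

*Step 3: comparing two limits.* Let $\mathcal F_0$ be any geometric point of $\mathcal X_{G,S}$. Deform it to a family $\mathcal F$ over a trait with generic point in $\mathcal U_m\cap\mathrm{Bun}_G^\circ$. By projectivity and (V), after a finite extension the generic fibre has a second extension $\mathcal F'$ lying in $\mathcal U_m$.

The two families give lattices $L_{\mathcal F}$ and $L_{\mathcal F'}$ in the generic fibre of $L$. Some $s_\psi$ generates a power of $L_{\mathcal F'}$ and lies in the same power of $L_{\mathcal F}$. By Step 2,
$$L_{\mathcal F}\subset L_{\mathcal F'}\ \Longrightarrow\ \mathcal F_0\in\mathcal U_m.\tag{5}$$
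The inclusion holds whenever a global section of a positive power of $L$ is nonzero at $\mathcal F_0$. Hence $\mathcal U_m$ is the complement of the stable base locus of $L$. In particular it does not depend on $m$.

*Step 4: semistable points lie in $\mathcal U_m$.* Suppose $\mathcal F_0$ is semistable. Let $\mathcal G_w$ be the image of $\mathcal F\cap\pi^w\mathcal F'$ in $\mathcal F_0$. By the Cartan decomposition at the generic points, the saturations of the $\mathcal G_w$ form a $G$-filtration. Saturating can only increase
$$c=\sum_w w\,\chi(\mathcal G_w/\mathcal G_{w+1}),$$
so $c\le0$. The sheaves $\pi^{-w}\mathcal F\cap\mathcal F'$ increase from $\pi^{-w}\mathcal F$, for $w\ll0$, to $\mathcal F'$. Their successive quotients are the $\mathcal G_w$. Therefore $L_{\mathcal F'}=\pi^cL_{\mathcal F}$, and (5) applies.

*Step 5: the converse.* Let $\mathcal F_0\in\mathcal U_m$ and fix a $G$-filtration. By Step 3 we may take $m$ so large that all $\operatorname{gr}_w\mathcal F_0(m)$ have vanishing $H^1$. The induced filtration of $V$ is admissible. On each component the weights sum to zero. So (3) reads $\sum w\,\chi(\operatorname{gr}_w\mathcal F_0)\le0$. ∎

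This proves Theorem A for simple adjoint groups.

## 5. All reductive groups

Let $G$ be connected and reductive. Write $G_{\rm ad}\times G/[G,G]=\prod H_j$, with each $H_j$ simple adjoint or $\mathbb G_m$. The map $G\to\prod H_j$ is an isogeny. Let $Z$ be its kernel and $e$ the exponent of $Z$. The preimages $\tilde H_j\subset G$ of the $H_j$ are central extensions by $Z$, and $G$ is their central product.

For $H_j=\mathbb G_m$, let $\mathcal X_{H_j}$ be the stack of torsion-free sheaves of rank one. It is smooth, with local equations $q=t_0$ or $q=t_0t_1$ [F2]. In each degree, its semistable locus for the canonical polarization has a projective good moduli space [Ca, Pa].

Let $\mathcal X_j'$ be the smooth stack obtained from $\mathcal X_{H_j}$ by taking an $e$-th root of every local branch of the boundary [MO]. The same construction on $\overline{\mathcal M}_g$ gives the stack $\overline{\mathcal M}_g^{(e)}$ of twisted stable curves $\mathcal C$ with stabilizer $\mu_e$ at every node [Ol, Ch]. The natural maps $\mathcal X_j'\to\overline{\mathcal M}_g^{(e)}$ again have the monomial form (2), so they are flat. Let $\mathcal P$ be the fibre product of the $\mathcal X'_j$ over $\overline{\mathcal M}_g^{(e)}$. It is flat over $\overline{\mathcal M}_g$.

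**Lemma 5.1.** *Over $\mathcal X_j'$, the $Z$-gerbe on $C^\circ$ of liftings of the $H_j$-bundle to $\tilde H_j$ extends canonically to a $Z$-gerbe on $\mathcal C$. The extension is trivial étale locally on the coarse curve $C$.*

*Proof.* We work on smooth charts. By Artin's comparison theorem, local cohomology with coefficients in $Z$ may be computed in the classical topology. Over $\mathcal X_{H_j}$, a small neighbourhood $U$ of a node has equation $xy=q$, with $q$ a monomial in the $t_i$.

The set $U^\circ$ is covered by $\{x\ne0\}$ and $\{y\ne0\}$. Each retracts onto a circle, so a lifting exists on each. On the intersection the two liftings differ by a $Z$-torsor. The fundamental group of the intersection is free abelian on the loops in $x$ and in the $t_i$. Changing the first lifting makes the torsor trivial on the $x$-loop. Passing to $\mathcal X'_j$ makes it trivial on the other loops. So over $\mathcal X_j'$ a lifting exists on all of $U^\circ$.

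Two such liftings differ by a $Z$-torsor on $U^\circ$. Pull it back to the chart $U'$ of $\mathcal C$, where $x=x'^e$ and $y=y'^e$. It becomes trivial on the dense open set $\{x'\ne0\}$, hence on the manifold $U'^\circ$.

Now take the direct image of the lifting gerbe under $C^\circ\hookrightarrow\mathcal C$. Inside it, take the substack of objects locally isomorphic to pullbacks of liftings on such sets $U^\circ$. We have shown that this substack is locally nonempty and locally connected. Its band is $Z$, because $\mathcal C$ is normal. The construction commutes with smooth base change, so it descends from the charts. ∎

Let $\mathcal K$ be the sum of the pullbacks of these gerbes to the twisted curve over $\mathcal P$. On $C^\circ$ it is the gerbe of liftings to $G$.

**Definition 5.2.** An $S$-point of $\mathcal X_G$ is an $S$-point of $\mathcal P$ together with a section of $\mathcal K$ over $\mathcal C_S$. It is *semistable* if each underlying point of $\mathcal X_{H_j}$ is semistable.

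Thus an object consists of one sheaf for each $H_j$, roots of their boundary parameters, and a lifting of the structure group. On a smooth curve this is just a $G$-bundle, with its usual semistability. For simple adjoint $G$ we recover Definition 2.2.

**Lemma 5.3.** *The morphism $\mathcal X_G\to\mathcal P$ is proper and étale, of Deligne–Mumford type.*

*Proof.* By proper base change, the locus in $\mathcal P$ where $\mathcal K$ is trivial on the geometric fibre is open, and there $\mathcal K$ has sections étale locally on the base. Over this locus $\mathcal X_G$ is a torsor under the stack of $Z$-torsors on $\mathcal C$. That stack is proper and étale over the base, because $e$ kills $Z$ [Ch].

It remains to show that the locus is closed. Smooth curves are dense in $\mathcal P$ by flatness. So take a trait in $\mathcal P$ with smooth generic curve, and a section of $\mathcal K$ on that curve. Étale locally on $C$ the gerbe is trivial, and the section is a $Z$-torsor.

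After a ramified base change, this torsor extends over the generic points of the special fibre by Abhyankar's lemma. It then extends over $C^\circ$ by purity. A node has equation $xy=\pi^{en}$ and local fundamental group $\mathbb Z/en$. The chart of $\mathcal C$ corresponds to the subgroup $e\mathbb Z/en$, on which every $Z$-torsor is trivial. So the section extends over $\mathcal C$. ∎

*Proof of Theorem A.* By Lemma 5.3, $\mathcal X_G$ is algebraic and flat over $\overline{\mathcal M}_g$. If $G$ is simple, then $\mathcal P=\mathcal X_1'$, so $\mathcal X_G$ is smooth with normal crossing boundary.

The topological type is locally constant on $\mathcal X_G$, since each $\mathcal X_{H_j}$ is smooth and $\pi_1(G)\subset\prod\pi_1(H_j)$. Fix a type. The fibre product over $\overline{\mathcal M}_g$ of the corresponding stacks $\mathcal X^{ss}_{H_j}$ has a projective good moduli space, namely the fibre product of their moduli spaces.

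The map from $\mathcal X_G^{ss}$ to this product of stacks is proper, quasi-finite and of Deligne–Mumford type. It is therefore a relative coarse space map followed by a finite map. Hence $\mathcal X_G^{ss}$ has a good moduli space, finite over a projective one. It is flat because the stack is flat. Its fibre over a smooth curve is Ramanathan's space, by base change and uniqueness of good moduli spaces. ∎

## 6. Theta functions and conformal blocks

Let $G$ be simple and simply connected, with dual Coxeter number $h^\vee$. We use the following known facts.

* The map $\mathrm{Bun}_G\to\overline{\mathcal M}_g$ is smooth with irreducible fibres. It carries a line bundle $\Theta$ whose $\ell$-th power has direct image $\mathbb V^*_{\mathfrak g,\ell}$ [BF, Proposition 5.1, Theorem 1.7].
* On smooth curves $\Theta^{2h^\vee}\cong L$ [LS]. Since the fibres are smooth and irreducible, this holds on $\mathrm{Bun}_G$ up to a line bundle from the base.
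* On a smooth curve, unstable bundles have codimension at least $2$. Unless $(g,G)=(2,\mathrm{SL}_2)$, the same is true of the complement of the *regularly stable* bundles, meaning the stable bundles with only central automorphisms [F1, II.6].

Work over a connected affine étale chart $S$ on which $\Theta^{2h^\vee}\cong L$, the log canonical bundle of $S$ is trivial, and the boundary has an equation $q=0$. Write $X=X_{G,S}$. It is a normal variety.

Define $\Theta_\ell$ as the extension of $\Theta^\ell$ from $\mathrm{Bun}_G^\circ$ to $\mathcal X_G$ whose local sections are those $s$ for which $s^{2h^\vee}$ is a regular section of $L^\ell$. It is a line bundle because $\mathcal X_G$ is smooth. The definition does not depend on the choices, so it globalizes.

Fix a nonzero section $\vartheta$ of $\Theta$ over $S$. Let $H$ be the ample $\mathbb Q$-Cartier $\mathbb Q$-divisor on $X$ whose pullback is $\frac1{2h^\vee}\operatorname{div}(\vartheta^{2h^\vee})$. Writing sections as rational functions times $\vartheta^\ell$, we see that the direct image of $\Theta_\ell$ on $X$ is $\mathcal O_X(\lfloor\ell H\rfloor)$.

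### Discrepancies

Let $\mathcal B$ be the stack of $G$-bundles on all twisted curves whose coarse curve comes from $S$. It is smooth over the stack of twisted curves, which is locally a root stack of $S$ along the boundary [Ol]. Its relative tangent complex is $R\Gamma(\operatorname{ad}E)[1]$. Hence $\mathcal B$ is smooth with normal crossing boundary, and
$$\omega_{\mathcal B}(\log)\cong L^{-1}.\tag{6}$$

The direct image of $\operatorname{ad}E$ on the coarse curve is torsion-free. It is a $G_{\rm ad}$-sheaf, because over a smooth chart the nodes have codimension $2$ in a normal total space. It is balanced, because smooth curves are dense. This gives a map $\mathcal B\to\mathcal X_{G_{\rm ad}}$. Let $\mathcal B^{ss}$ be the preimage of the semistable locus. Since $X$ is finite over $X_{G_{\rm ad},S}$, normality gives a map $\mathcal B^{ss}\to X$. It is étale on the regularly stable locus.

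By (6), $\vartheta^{-2h^\vee}$ is a rational canonical form on $X$. On a resolution $f:\tilde X\to X$, let $K$ be its divisor. Define numbers $a(D)$, for prime divisors $D$, by
$$K+2h^\vee f^*H=\sum_D\,(a(D)-1)\,D.\tag{7}$$
Equivalently, $a(D)=1+\frac1n\operatorname{ord}_D(s^{-1})$, where $s$ generates $L^n$ near the centre of $D$ on $X$ and $s^{-1}$ is read as a pluricanonical form.

**Lemma 6.1.**

1. *We have $a(D)\ge0$, with strict inequality unless $D$ lies over $\{q=0\}$.*
2. *If $D$ is a prime divisor of $X$ not in the boundary, then $a(D)=1$ and $H$ has an integral coefficient along $D$.*
3. *Each prime boundary divisor of $\mathcal B^{ss}$ induces a divisorial valuation $D$ with $a(D)=0$. Every prime boundary divisor of $X$ arises in this way.*

*Proof.* (1) By (V), there is a smooth variety $T$, generically finite over $X$, with a smooth divisor $D'$ inducing $D$ and a lift $T\to\mathcal X_G^{ss}$. Shrink $T$ so that the curves are smooth off $D'$. Bundles extend across closed points of regular surfaces. So, near the generic point of $D'$, the $G$-bundle on $C_T^\circ$ extends to the twisted curve with regular total space. This gives a generically étale map $T\to\mathcal B^{ss}$.

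Logarithmic top forms pull back to logarithmic top forms, and regular ones to regular ones. This can be checked after base change to a smooth chart of $\mathcal B$. By (6), $a(D')\ge0$, and $a(D')\ge1$ if $D'$ is not over the boundary. By Riemann–Hurwitz, $a(D')$ is a positive multiple of $a(D)$.

(2) This is clear on the regularly stable locus, which leaves only $(g,G)=(2,\mathrm{SL}_2)$. There the fibres are $\mathbb P^3$ with $\Theta=\mathcal O(1)$, by Narasimhan–Ramanan. The only remaining divisor is the Kummer surface. Its coefficient in (7) is zero because $K+4H$ has degree zero on the fibres.

(3) We first show that a general point of a boundary divisor $\mathcal D$ of $\mathcal B$ has finite automorphism group. Its curve has one node, with local monodromy $c$ of finite order. We may take $c$ in a maximal torus $T_0$ of a maximal compact subgroup $G_0$.

Two bundles on this curve with the same $c$ are isomorphic on the formal neighbourhood of the node. They are also trivial on the affine curve $C^\circ$. Their gluing data lie in $G(\mathbb C((x)))\times G(\mathbb C((y)))$, which is generated by root subgroups. So they lie in a connected family. The boundary of $\mathcal B$ is smooth over one-nodal curves, so both lie in $\mathcal D$.

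By semicontinuity it suffices to find one such bundle with $H^0(\operatorname{ad}E)=0$. Holomorphic sections of unitary flat bundles are flat. So we need a representation of the genus $g$ surface group in $G_0$ that has finite centralizer and sends the vanishing cycle to $c$. Use standard generators $a_i,b_i$, and send those not mentioned to $1$.

* If the node is nonseparating, send $a_1$ to $c$ and $b_1$ to a regular element of $T_0$. Send $a_2$ to a regular element of a maximal torus meeting $T_0$ in a finite group.
* If the node is separating, let $w\in G_0$ lift a Coxeter element. It fixes no nonzero vector of $\mathfrak t$, so $c=[w,s]$ for some $s\in T_0$. By Kostant's theorem $w$ is regular, so the common centralizer $\mathfrak a\subset\operatorname{Lie}G_0$ of $w$ and $s$ is abelian. It lies in $\operatorname{Lie}Z_{G_0}(c)$, and meets the centre of that algebra trivially because the centre lies in $\mathfrak t$. Hence $\mathfrak a\cap\operatorname{Ad}(u)\mathfrak a=0$ for general $u\in Z_{G_0}(c)$. Use the pair $(w,s)$ on one side of the node and $(usu^{-1},uwu^{-1})$ on the other.

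Thus $\mathcal B$ is Deligne–Mumford at the generic point of $\mathcal D$. If $\mathcal D$ meets $\mathcal B^{ss}$, an étale chart there is generically finite over $X$. So $\mathcal D$ induces a divisorial valuation, and (6) gives $a=0$.

Conversely, let $D$ be a boundary divisor of $X$. The lift constructed in (1) sends $D'$ into some $\mathcal D$. Then $\mathcal D$ dominates $D$, so it induces $D$. ∎

### Proof of Theorem B(1)

Take a log resolution $f$ and a small rational $\varepsilon>0$. Put
$$M=K+\big\lceil(\ell+2h^\vee)f^*H+\varepsilon\operatorname{div}q\big\rceil .$$
By Kawamata–Viehweg vanishing, $\mathcal O(M)$ has no higher direct images on $X$ or on $S$. By (7), the coefficient of $D$ in $M$ is
$$\big\lceil\ell\operatorname{ord}_Df^*H+a(D)-1+\varepsilon\operatorname{ord}_Dq\big\rceil .$$
Lemma 6.1 shows that this is at least $\lfloor\ell\operatorname{ord}_Df^*H\rfloor$, with equality when $D$ is not exceptional. Hence $f_*\mathcal O(M)=\mathcal O_X(\lfloor\ell H\rfloor)$, and this sheaf has no higher cohomology.

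It is the direct image of the $S$-flat sheaf $\Theta_\ell$ under a good moduli map. So it is $S$-flat, its formation commutes with base change, and it computes the cohomology of $\Theta_\ell$. Cohomology and base change now gives fibrewise vanishing and local freeness. On a smooth curve the sections are the usual generalized theta functions, since the unstable locus has codimension at least $2$. ∎

### Proof of Theorem B(2)

First, the trivial bundle is semistable on every stable curve. For a sheaf $\mathcal G$, put
$$\deg\mathcal G=\chi(\mathcal G)+\tfrac12\sum_v\operatorname{rk}_v\mathcal G\cdot\deg\omega_C|_{C_v}.$$
This is additive and vanishes on $\mathcal O_C$. An ideal sheaf supported on a subcurve that meets its complement in $n$ points has degree at most $-n/2$. So all subsheaves of $\mathcal F=\mathfrak g\otimes\mathcal O_C$ have degree at most $0$. For a $G$-filtration we get $\sum w\,\chi(\operatorname{gr}_w\mathcal F)=\sum_w\deg\mathcal F_{\ge w}\le0$.

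The open substack $\mathrm{Bun}_{G,S}\subset\mathcal B$ has one prime divisor over each component of $\{q=0\}$. Each contains the trivial bundle, so it meets $\mathcal B^{ss}$. By Lemma 6.1(3) these divisors induce valuations $D_j$ with $a(D_j)=0$.

Choose a projective log resolution $\tilde X$ on which the $D_j$ appear. Let $\Delta$ be the reduced sum of all other exceptional or boundary divisors. Regularity on the smooth stack $\mathrm{Bun}_{G,S}$ can be tested in codimension one. Therefore
$$\Gamma(S,\mathbb V^*_{\mathfrak g,\ell})=H^0(\mathrm{Bun}_{G,S},\Theta^\ell)=H^0\big(\tilde X\setminus\Delta,\ \lfloor\ell f^*H\rfloor\big),\tag{8}$$
compatibly with products.

Choose a general effective $\Gamma\sim_{\mathbb Q}2h^\vee H$ with small coefficients, and put
$$\Xi=f^*\Gamma+\sum_D(1-a(D))D-\varepsilon\operatorname{div}q=\Xi^+-\Xi^-,$$
where $\Xi^\pm$ are the positive and negative parts. By (7), $K+\Xi\sim_{\mathbb Q}0$. By Lemma 6.1, for small $\varepsilon$ all coefficients of $\Xi$ are less than $1$, and $\Xi^-$ is supported on $\Delta$.

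For small rational $\varepsilon'>0$, put $J=\Xi^-+\varepsilon'\Delta$. It is effective with support exactly $\Delta$, and
$$J\sim_{\mathbb Q}K+\Xi^++\varepsilon'\Delta .$$
Thus $J$ and $J+f^*H$ are both $\mathbb Q$-linearly equivalent to adjoint divisors of klt pairs whose boundaries contain the big divisor $f^*\Gamma$. The multigraded section ring of finitely many such divisors is finitely generated over $\mathcal O(S)$ [BCHM, Corollary 1.1.9]. Hence
$$\bigoplus_{n,\ell\ge0}H^0\big(\tilde X,\ \lfloor nJ+\ell(J+f^*H)\rfloor\big)$$
is finitely generated. Restriction to $\tilde X\setminus\Delta$ maps it onto the direct sum of the spaces (8). So the algebra of conformal blocks is finitely generated. ∎
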